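\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmn}{Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
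\newcommand{\sG}{\mathscr{G}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\hg}{\hat{\mathfrak{g}}}
\newcommand{\hl}{\hat{\mathfrak{l}}}
\newcommand{\hm}{\hat{\mathfrak{m}}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{The Harris--Viehmann formula in each cohomological degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the $\rho$-part of the cohomology of a non-basic moduli space of $p$-adic shtukas is a sum of parabolic inductions in every degree, provided that an explicit $L$-function of $\rho$ is holomorphic at $0$ and $1$. No Hodge--Newton condition is imposed, and the second isocrystal is arbitrary. We also prove that this condition is necessary for the non-induced strata to have no cohomology. The converse is unconditional for $\GL_n$ and for cuspidal parameters, and in general it needs the existence of a representation with a given cuspidal parameter. For arbitrary $\rho$ we obtain a formula in each degree with an effective error term.
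\end{abstract}

\section*{Introduction}
Let $G$ be a quasi-split reductive group over a $p$-adic field $E$. For $b,b'\in B(G)$, let $\cM^{\le\mu}_{b,b'}$ be the space of modifications $\sE_b\dashrightarrow\sE_{b'}$ of $G$-bundles on the Fargues--Fontaine curve bounded by $\mu$. Let $P$ be a parabolic subgroup containing the Harder--Narasimhan parabolic of $\sE_b$, and let $L$ be its Levi factor. Then $\sE_b$ has a canonical $P$-reduction, whose Levi quotient is $\sE_{b_0}$ for some $b_0\in B(L)$.

Gaisin and Imai \cite[Theorem 4.26]{GI} proved that each cohomology group of the open part $\cM^{\mu}_{b,b'}$ is parabolically induced from $L$, if $b'$ is basic and $(b,b',\mu)$ is Hodge--Newton reducible for $L$. Without reducibility, the Harris--Viehmann conjecture (\cite{RV}, corrected in \cite{BM}) predicts such a formula only for the alternating sum. We study the individual groups.

For a representation $V$ of ${}^LG$ and a smooth representation $\rho$ of $J_b(E)$, we put
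\[
 R\Gamma(G,b,b',V)[\rho]=i_{b'}^*T_V\,i_{b!}\rho ,
\]
where $T_V$ is the Hecke operator on $\Bun_G$. For the representation $V=r_\mu$ attached to $\mu$, this is the $\rho$-part of the compactly supported intersection cohomology of $\cM^{\le\mu}_{b,b'}$, suitably normalized. We call a semisimple L-parameter $\psi$ of $L$ \emph{$G$-regular} if
\[
 R\Gamma\bigl(W_E,(\hg/\hl)\circ\psi\bigr)=0 .
\]
Equivalently, $(\hg/\hl)\circ\psi$ contains none of the characters $1,|\cdot|,|\cdot|^{-1}$; that is, its $L$-function is holomorphic at $0$ and $1$. There is no condition on $\hl\circ\psi$.

\begin{thmn}
Let $\rho$ be irreducible, with $G$-regular Fargues--Scholze parameter $\psi$. For all $b'$ and $V$ there is a $J_{b'}(E)\times W_E$-equivariant isomorphism
\[
 R\Gamma(G,b,b',V)[\rho]\cong\bigoplus_{c\in B(L),\ c\mapsto b'}\Ind_{P_c(E)}^{J_{b'}(E)}R\Gamma(L,b_0,c,V|_{{}^LL})[\rho].
\]
\end{thmn}
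This is Theorem \ref{thm:main}. Induction is normalized, and for basic $b'$ there is at most one summand.

The geometric reason for the formula is the following. A modification carries the $P$-reduction of $\sE_b$ to one of $\sE_{b'}$, and the class $c$ of its Levi quotient stratifies $\cM^{\le\mu}_{b,b'}$. We call a stratum \emph{non-induced} if $c$ does not map to $b'$. In the situation of \cite{GI} there are no such strata. We show that for $G$-regular $\psi$ they have no $\rho$-part, and that this characterizes regularity.

\begin{thmn}
Suppose that the non-induced strata have no $\rho$-part, for all $b_0,b',\mu$ and all $\rho$ with parameter $\psi$. If $\psi$ satisfies condition $(\dagger)$ of Section \ref{sec:conv}, then $\psi$ is $G$-regular.
\end{thmn}
This is Theorem \ref{thm:conv}. Condition $(\dagger)$ holds for all $\psi$ if $G=\GL_n$. For any $G$ it holds if $\psi$ factors through a maximally split maximal torus, or if $\psi$ is the parameter of some $\rho$ and is cuspidal. In general it follows from the local Langlands conjecture. We have not been able to remove it, or to use only basic $b'$ in the converse.

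Our last result has no hypothesis on $\rho$. Write $H^i_G$ and $H^i_L$ for the cohomology groups of the two sides of the formula above.

\begin{thmn}
For every irreducible $\rho$ there are representations $\Pi^i$ of $J_{b'}(E)\times W_E$ of finite length such that $[H^i_G]=[H^i_L]+[\Pi^i]+[\Pi^{i+1}]$ for all $i$.
\end{thmn}
This is Theorem \ref{thm:all}; its alternating sum is the Harris--Viehmann formula. We do not determine the $\Pi^i$. They cannot be omitted: for basic $b'$, Hodge--Newton reducibility is necessary for the formula to hold in each degree for all $\rho$ (Proposition \ref{prop:HN}).

Under Hodge--Newton type conditions, the formula is due to Mantovan \cite{Man}, Hansen \cite{HanH}, Gaisin--Imai \cite{GI} and Hamann--Imai \cite{HI}. Nair--Zhou \cite{NZ} treat data of abelian type, and Wu \cite{Wu} allows general $\mu$ and non-basic $b'$. Without such conditions, Nguyen \cite{Ng} obtained the formula for $\GL_n$ and generic sums of cuspidal parameters, and Hamann \cite{Ham} studied generic toral parameters through Eisenstein series. Our regularity is a relative form of the Langlands--Shahidi condition of Hamann--Lee \cite{HL}; see also the conjectures in \cite{HanB}. Hamann, Hansen and Scholze \cite{HHS} have announced a sequel on Hecke operators, Eisenstein series and local Shimura varieties, and we claim no priority for the alternating sum formula.

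Our main tool is a commutator relation which lets vector fields on the stack of L-parameters act as derivations on sheaves on $\Bun_G$. The idea comes from the derived Satake category: see Beraldo \cite{Ber} and the commutator relations of Liu--Wang and Liu \cite{LW,Liu} for algebraic curves, and Bando \cite{Ban} for derived Satake in our setting. We prove the relation we need directly.

Section \ref{sec:bun} collects facts about sheaves on $\Bun_G$. Section \ref{sec:comm} proves the commutator relation, and Section \ref{sec:par} turns it into a derivation at a regular parameter. The three theorems are proved in Sections \ref{sec:main}, \ref{sec:conv} and \ref{sec:all}.

\section{Sheaves on the stack of $G$-bundles}\label{sec:bun}
Fix $A\subset T\subset B\subset G$, a maximal split torus, its centralizer and a Borel subgroup. Let $\Gamma$ be the absolute Galois group of $E$, $\varpi$ a uniformizer, and $\mathbb F_q$ the residue field. Let $\Lambda=\overline{\mathbb Q}_\ell$ with $\ell\ne p$, and fix $\sqrt q$. As in \cite{HHS}, we use the six functors of \cite{Sch}; on $\Bun_G$ they give the category $D_{\mathrm{lis}}$ of \cite{FS}. Categories are stable $\infty$-categories, and equalities of morphisms are meant up to homotopy. We write $\Div$ for the space of degree one divisors. The sheaves on $\Bun_G\times\Div^I$ produced by Hecke operators are viewed as $W_E^I$-equivariant sheaves on $\Bun_G$.

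Fix a faithful representation $r$ of $G$. Put $(\mu,\mu')=\sum_\chi\langle\chi,\mu\rangle\langle\chi,\mu'\rangle$, where $\chi$ runs through the weights of $r$ with multiplicity. This is a positive definite invariant form on $X_*(T)_{\mathbb Q}$.

Let $\eta_b\in X_*(A)^+_{\mathbb Q}$ be the Harder--Narasimhan vector of $\sE_b$. Let $P_b\supset L_b$ be the standard parabolic and Levi subgroups defined by $\eta_b$, and $b_*\in B(L_b)$ the basic element given by the canonical reduction. Our signs are such that the Hecke operator of a cocharacter $\lambda$ of a torus adds $\lambda$ to $\eta$. We use the following standard inequalities (\cite[\S1, \S5]{CFS}, \cite[Theorem III.2.3]{FS}).
\begin{itemize}
\item[(a)] If $b'<b$, then $|\eta_{b'}|<|\eta_b|$. If $\sE_b$ has a parabolic reduction with Levi quotient $\sE_c$, then $|\eta_b|\le|\eta_c|$.
\item[(b)] If $\sE_{b'}$ has a $P_b$-reduction whose Levi quotient lies on the same component of $\Bun_{L_b}$ as $b_*$, then $b'\ge b$.
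\item[(c)] If $c$ is basic and $c'$ is in the support of $T_Vi_{c!}\tau$, then $\eta_{c'}-\eta_c$ is in the convex hull of the weights of $V$.
\end{itemize}

The functors $i_b^*$, $i_{b!}$ and $i_{b\sharp}$ between $D(\Bun_G)$ and $D(J_b(E))$ are the renormalized ones of \cite[\S1.1]{HanB}. Here $i_{b\sharp}$ is left adjoint to $i_b^*$. Its values are supported on $\{b'\le b\}$, and there is a map $i_{b\sharp}\to i_{b!}$ which is an isomorphism at $b$.

For a parabolic $Q$ with Levi factor $M$ and unipotent radical $U_Q$, let $\Eis_Q$ be the normalized $!$-Eisenstein functor. It is transitive in $Q$. If $c\in B(M)$ has image $b$, then $Q$ defines a parabolic $Q_c\subset J_b$ with Levi factor $J_c$, and
\begin{equation}\label{eq:eis}
\begin{aligned}
 \Eis_Q i_{c!}&\cong i_{b!}\Ind_{Q_c(E)}^{J_b(E)}&&\text{if $\sE_c(\Lie U_Q)$ has slopes $\ge0$},\\
 \Eis_Q i_{c\sharp}&\cong i_{b\sharp}\Ind_{Q_c(E)}^{J_b(E)}&&\text{if $\sE_c(\Lie U_Q)$ has slopes $\le0$}.
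\end{aligned}
\end{equation}
See \cite[\S2.2]{HHS} for basic $c$; the general case follows by transitivity.

We call $c$ \emph{$Q$-dominant} if these slopes are positive. Then $J_c=J_b$. The $Q$-dominant points form an open subset of $\Bun_M$ which injects into $B(G)$. By \eqref{eq:eis}, $\Eis_Q$ is conservative on sheaves supported there. A cocharacter $\lambda$ of the split center of $M$ gives an autoequivalence $T_\lambda$ of $D(\Bun_M)$ which adds $\lambda$ to $\eta$. We call this \emph{twisting}. It can make any finite set of points $Q$-dominant.

A sheaf is \emph{finite} if the total cohomology of all its stalks has finite length. It \emph{has parameter} $\varphi$ if it is killed by a power of the maximal ideal $\mathfrak m_\varphi$ of the excursion algebra. For $c\in B(M)$, the parameter of an irreducible representation $\tau$ of $J_c(E)$ means that of $i_{c!}\tau$; it is induced from the Fargues--Scholze parameter of $\tau$ \cite[Theorem IX.7.2]{FS}. The functors $T_V$, $i_{b!}i_b^*$, $i_{b\sharp}i_b^*$ and $\Eis_Q$ preserve finiteness and are compatible with parameters (\cite[IX]{FS}, \cite[\S1]{HHS}).

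Choose $\xi\colon\mathbb G_m\to Z(\wh M)^\Gamma$ positive on the roots of the unipotent radical of $\wh Q$. We write $V_n$ for the weight spaces of $\xi$ in a representation $V$. The next lemma goes back to \cite{BG}; for Borel subgroups it is \cite[Theorem 6.1]{Ham}.

\begin{lem}\label{lem:fil}
For $V\in\Rep({}^LG^I)$, the sheaf $T_V\Eis_Q\sG$ has a finite $W_E^I$-equivariant filtration with $\gr_n\cong\Eis_QT_{V_n}\sG$. It is functorial in $\sG$, $V$ and $I$. On $T_{V\boxtimes V'}=T_VT_{V'}$ it forms a bifiltration with the filtration coming from $T_{V'}$, compatibly with the descriptions of the graded pieces.
\end{lem}
\begin{proof}
By base change, $T_V\Eis_Q\sG$ is a $!$-pushforward from the stack of $Q$-bundles together with a modification of the associated $G$-bundle. At each point the modified bundle inherits a $Q$-reduction. Stratify by the change $n$ of its $\xi$-degree. The strata are the semi-infinite orbits, which parametrize modifications of $Q$-bundles.

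Map a stratum to the stack of pairs consisting of the modified $Q$-bundle and the modification of the Levi quotient. This map is a twisted form of $\mathrm{Gr}_Q\to\mathrm{Gr}_M$. So it pushes the Satake sheaf of $V$ to that of $V_n$, up to a shift and a Tate twist \cite[VI.7, VI.9.6, IX.7.1]{FS}. These cancel against the normalization of $\Eis_Q$, by the formula for character twists in \cite[\S4.2]{HI}.

For the bifiltration, stratify the convolution stack also by the degree of the intermediate bundle. The compatibilities are those of the constant term functor with convolution and fusion \cite[VI.9.6]{FS}.
\end{proof}

For dominant $\lambda\in X_*(A)$, let $V_\lambda$ be the representation of ${}^LG$ of highest weight $\lambda$ in which $\Gamma$ fixes a highest weight vector $e_\lambda$. Fix a Frobenius element $\Fr\in W_E$ corresponding to $\varpi^{\pm1}$.

Let $b\in B(G)$, and let $\lambda=N\eta_b$ for a sufficiently divisible $N>0$. Twisting $b_*$ by $\lambda$ gives a point $b^+\in B(G)$ with $J_{b^+}=J_b$. On sheaves supported at $b$, put $\Theta_b=i_{b^+!}i_{b^+}^*T_{V_\lambda}$.

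\begin{lem}\label{lem:top}
In the filtration of $T_{V_\lambda}i_{b!}\tau=T_{V_\lambda}\Eis_{P_b}i_{b_*!}\tau$, only the top graded piece has a non-zero stalk at $b^+$. We have $\Theta_bi_{b!}\cong i_{b^+!}$, and $\Fr$ acts on $\Theta_b$ as the central element $t_b=\lambda(\varpi)^{\pm1}$ of $J_b(E)$. The sign does not depend on $b$.
\end{lem}
\begin{proof}
By (a), (c) and the triangle inequality, the other graded pieces are supported where $|\eta|<|\eta_b+\lambda|$. The top piece is $\Eis_{P_b}T_\lambda i_{b_*!}\tau$. The operator $T_\lambda$ twists by $\lambda(\cO(D))$. The map $D\mapsto\cO(D)$ from $\Div$ to $[*/E^\times]$ is the reciprocity map \cite[II.2]{FS}, which gives the action of $\Fr$.
\end{proof}

\begin{lem}\label{lem:frob}
Let $b'<b$, and define $t_b$ and $t_{b'}$ with the same sufficiently divisible $N$. Let $\tau$ be a representation of $J_b(E)$ lying in finitely many Bernstein blocks. Then the automorphism $\gamma=t_bt_{b'}^{-1}$ of $i_{b'}^*i_{b\sharp}\tau$ is killed by a non-zero polynomial.
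\end{lem}
\begin{proof}
Smooth representations have finite cohomological dimension. So we may assume that $\tau=\text{c-}\Ind_K^{J_b(E)}\Lambda$ for an open pro-$p$ subgroup $K$. Then $i_{b'}^*i_{b\sharp}\tau$ is compact, and it suffices to show that $\gamma$ is locally finite on its cohomology.

Let $\mathcal N$ parametrize $P_b^-$-bundles with an isomorphism of the Levi quotient with $\sE_{b_*}$. Let $Z$ be the fiber of $\mathcal N/K\to\Bun_G$ over the $\overline{\mathbb F}_q$-point $\sE_{b'}$. By \cite[Proposition VII.7.2]{FS}, our complex is the homology of $Z$, up to normalization. The complement of the origin in $\mathcal N$ is a spatial diamond \cite[Proposition V.3.6]{FS}. Hence $Z$ is a quasi-separated locally spatial diamond. It is cohomologically smooth by \cite[Theorem V.3.7]{FS}.

The cohomology of a quasi-compact open $Z'\subset Z$ commutes with direct sums of constant sheaves. So each homology group of $Z'$ is finite-dimensional. It remains to exhaust $Z$ by $\gamma$-stable quasi-compact opens.

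Choose representatives of $b_*$ and $b'$ satisfying the decency equation $(b\sigma)^N=(N\nu_b)(\varpi)\sigma^N$. Then $Z$ descends to a diamond $Z_0$ over $\mathbb F_{q^N}$. The $q^N$-Frobenius of a test object $S$ induces the identity of $X_S$. By decency, it induces on $\sE_b$ and $\sE_{b'}$ the automorphisms $(N\nu_b)(\varpi)^{-1}$ and $(N\nu_{b'})(\varpi)^{-1}$. Thus $\gamma^{\pm1}$ is induced by the absolute $q^N$-Frobenius of $Z_0$, up to a scalar from the normalization. This Frobenius is the identity on $|Z_0|$. So the preimages of the quasi-compact opens of $Z_0$ have the required property.
\end{proof}

\section{A commutator relation on the Hecke stack}\label{sec:comm}
The diamond $\Div$ is proper and cohomologically smooth. Its dualizing complex is $\Lambda(1)[2]$, where $\Lambda(1)$ is the cyclotomic character. We put
\[
 \fT=R\Gamma(W_E,T_{\hg}(-))\colon D(\Bun_G)\longrightarrow D(\Bun_G).
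\]
Fusion identifies $\fT T_V$ with $T_V\fT$. Restriction to the diagonal of $\Div^2$, followed by the action $\hg\otimes V\to V$, gives a $W_E$-equivariant map $\mathrm{act}\colon\fT T_V\to T_V$.

\begin{prop}\label{prop:comm}
There is a natural transformation $a\colon\fT\to\mathrm{id}$ such that, for every dominant $\lambda\in X_*(A)$,
\[
 aT_{V_\lambda}-T_{V_\lambda}a=\mathrm{act}
\]
as transformations of functors $D(\Bun_G)\to D(\Bun_G\times\Div)$.
\end{prop}

We first attach a cohomology class to a modification. Let $Z$ be a v-stack with a map $x\colon Z\to\Div$, and let $Z_x\subset Z\times\Div$ be its graph. This is a section of a smooth map, so
\[
 H^{i+2}_{Z_x}(Z\times\Div,\Lambda(j+1))=H^i(Z,\Lambda(j)).
\]
In particular the diagonal has a class $[\Delta]\in H^2(\Div^2,\Lambda(1))$.

A vector bundle on $X_Z$ restricts to the divisors $D_w$ for $w\in\Div$. So it has Chern classes on $Z\times\Div$, pulled back from the stack of vector bundles on $D_w$. If two bundles are identified away from $D_x$, their classifying maps are identified away from $Z_x$. Hence the difference of their classes has a canonical lift with support in $Z_x$.

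For line bundles this gives
\[
 c_1(\cO(D_y)|_{D_x})=m[\Delta]
\]
with a constant $m\in\Lambda$. Fixing $y$, we see that $m$ is the class of $\cO(1)$ in $H^2(W_E,\Lambda(1))=\Lambda$. Up to sign, this is the cup product of the unramified class with the Kummer class of $\varpi$. Thus $m\ne0$ by local class field theory.

For a modification $\sE\dashrightarrow\sE'$ of $G$-bundles at $x$, let
\[
 \theta(\sE,\sE')\in H^2(Z,\Lambda(1))
\]
be the class obtained in this way from $\mathrm{ch}_2(r\sE')-\mathrm{ch}_2(r\sE)$. It has the following properties.
\begin{itemize}
\item[(i)] It depends only on the modification over a neighborhood of $Z_x$ in $Z\times\Div$, by excision.
\item[(ii)] For a modification of $B$-bundles it equals the class of the induced modification of $T$-bundles, because $\mathrm{ch}_2$ is additive.
\item[(iii)] For a modification of $T$-bundles of type $\mu$, twisting both bundles by $\lambda(\cO(D_y))$ adds $m^2(\mu,\lambda)[\Delta]$.
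\end{itemize}
To see (iii), pass to a finite \'etale cover which splits $T$. Since $\mathrm{ch}_2=c_1^2/2$ on line bundles, we find
\[
 \theta(\sE,\sE')=\frac m2\sum_\chi\langle\chi,\mu\rangle\bigl(c_1(\chi\sE|_{D_x})+c_1(\chi\sE'|_{D_x})\bigr).
\]

\begin{proof}[Proof of Proposition \ref{prop:comm}]
Cup product with $\theta$ on the Hecke stack gives $\theta_V\colon T_V\to T_V(1)[2]$ for $V\in\Rep({}^LG)$. Let $\cS$ be the Satake sheaf of $V\boxtimes V_\lambda$ on the Hecke stack with legs $x,y$. It is the pushforward from either of the two convolution stacks. Hence $\theta_VT_{V_\lambda}$ and $T_{V_\lambda}\theta_V$ come from two maps $\cS\to\cS(1)[2]$. By (i), these maps agree where $x\ne y$.

As $\cS$ is universally locally acyclic over $\Div^2$, we have $\Delta^!\cS(1)[2]=\Delta^*\cS$. So the difference of the two maps is the Gysin image of an endomorphism $\Omega$ of $\Delta^*\cS$:
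\begin{equation}\label{eq:Omega}
 \theta_VT_{V_\lambda}-T_{V_\lambda}\theta_V=[\Delta]\cdot\Omega .
\end{equation}
By the Satake equivalence, $\Omega$ is given on each component of $\Bun_G$ by an element of $\End_{{}^LG}(V\otimes V_\lambda)$.

We compute this element. Each component contains a bundle induced from a $T$-bundle, since $X_*(T)_\Gamma\to\pi_1(G)_\Gamma$ is surjective. Fix such a bundle as the source of the modifications, and apply the constant term functor for $B$. It turns $\cS$ into the weight-graded local system $V\boxtimes V_\lambda$ on $\Div^2$, up to shifts and twists.

Each of the two maps preserves the filtration by the degree of the intermediate $B$-bundle. By (ii), it acts on the graded pieces by the class $\theta$ for $T$. By (iii), the diagonal block of their difference on $V\boxtimes e_\lambda$ is therefore $[\Delta]\cdot m^2h$, where $h$ acts on the weight $\mu$ of $V$ by $(\mu,\lambda)$.

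The corresponding block of $\Omega$ is a $\Gamma$-invariant element of $\End(V)$. Multiplication by $[\Delta]$ is injective on such elements. Indeed, after fixing $y$ it becomes the natural isomorphism
\[
 \End(V)^\Gamma\longrightarrow H^2(W_E,\End(V)(1))=\End(V)_\Gamma .
\]
So this block of $\Omega$ is $m^2h$. The block determines $\Omega$, because $e_\lambda\otimes e_\lambda^*$ generates the $\wh G$-module $V_\lambda\otimes V_\lambda^*$. We conclude that
\[
 \Omega=m^2\sum_i x_i\otimes x^i ,
\]
where $\sum x_i\otimes x^i\in\hg\otimes\hg$ is the non-degenerate invariant tensor defined by $(\ ,\ )$.

Now take $V$ such that $\hg\to\End(V)$ is injective. The map
\[
 V\otimes V^*\to\hg,\qquad v\otimes v^*\mapsto m^2\sum_i\langle x_iv,v^*\rangle x^i
\]
is surjective. Choose an ${}^LG$-equivariant section $s$, and form the composite
\[
 T_{\hg}\xrightarrow{\ s\ }T_{V\otimes V^*}\xrightarrow{\ \theta_VT_{V^*}\ }T_{V\otimes V^*}(1)[2]\xrightarrow{\ \mathrm{ev}\ }\mathrm{id}\boxtimes\Lambda(1)[2].
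\]
By \eqref{eq:Omega}, its commutator with $T_{V_\lambda}$ is $[\Delta]$ times the action $\hg\otimes V_\lambda\to V_\lambda$. Define $a$ by integrating the composite over $x\in\Div$. Integration against $[\Delta]$ is restriction to the diagonal, so the relation follows.
\end{proof}

\section{Regular parameters}\label{sec:par}
Let $\varphi$ be a semisimple parameter of $G$, with centralizer $S_\varphi$. Let $\cX_G$ be the base change of the stack of L-parameters to the completed local ring of its coarse space at $\varphi$. It has a unique closed point $BS_\varphi$. Vector bundles on $\cX_G$ are projective objects, and they are summands of bundles attached to representations of ${}^LG$.

Let $\cC\subset D(\Bun_G)$ be generated under colimits by the finite sheaves with parameter $\varphi$. Its objects are $\mathfrak m_\varphi$-torsion. So the spectral action \cite[X.1]{FS} gives an action $*$ of $\mathrm{QCoh}(\cX_G)$ on $\cC$, which extends the Hecke operators with their Weil group actions.

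For a parameter of a Levi subgroup $M$ inducing $\varphi$, we have similarly $\cX_M$, with a map $\cX_M\to\cX_G$. If $\cV$ is a vector bundle on $\cX_G$, we write $\cV_n$ for the $\xi$-weight spaces of its pullback to $\cX_M$.

\begin{lem}\label{lem:vb}
Let $\sG$ be a finite sheaf on $\Bun_M$ with this parameter. Then $\cV*\Eis_Q\sG$ has a finite filtration with graded pieces $\Eis_Q(\cV_n*\sG)$.
\end{lem}
\begin{proof}
Write $\cV$ as the image of an idempotent $e$ on the bundle of some $V\in\Rep({}^LG)$. Choose a power of $\mathfrak m_\varphi$ which kills $\sG$ and $\Eis_Q\sG$. Modulo this power, $e$ is an endomorphism $e'$ defined before completion.

The space of cocycles is a closed subscheme of a power of $\wh G$, component by component. Hence, as in \cite{LZ}, $e'$ is a sum of composites
\[
 V\to V'\xrightarrow{\,(w_i)\,}V'\to V ,
\]
where $V'\in\Rep({}^LG^I)$, $(w_i)\in W_E^I$, and the outer maps are $\wh G$-equivariant. By Lemma \ref{lem:fil}, $e'$ acts on the filtered object $T_V\Eis_Q\sG$, and it acts on the graded pieces through its pullback to $\cX_M$. Take the colimit of the iterates of $e'$.
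\end{proof}

For the rest of this section we fix $b\in B(G)$. We put $L=L_b$ and $P=P_b$, and we assume that $\varphi$ is induced from a $G$-regular parameter $\psi$ of $L$.

\begin{lem}\label{lem:etale}
The map $\iota\colon\cX_L\to\cX_G$ is finite \'etale, with fiber $S_\varphi/S_\psi$ at the closed point.
\end{lem}
\begin{proof}
The map is affine, because $\wh G/\wh L$ is. Its tangent complex at $\psi$ is a shift of $R\Gamma(W_E,(\hg/\hl)\circ\psi)=0$ by \cite[VIII.2]{FS}, so it is \'etale. It sends the closed point to the closed point, and it is finite on coarse spaces \cite{DHKM}. Such a map is finite by \cite[Proposition 6.4]{Al}.
\end{proof}

Put $\cA=\iota_*\cO$, and let $\wt\cC$ be the category of $\cA$-modules in $\cC$. It has an action of $\mathrm{QCoh}(\cX_L)$; in particular the $T_V$ act on it. Let $\su\colon\wt\cC\to\cC$ be the forgetful functor and $\sv$ its left adjoint. Since $\cA$ is finite \'etale, the counit $\sv\su\to\mathrm{id}$ has a section. So $\su$ is faithful on homotopy categories, and every module is a retract of a free one.

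\begin{lem}\label{lem:strata}
The functor $\cA*-$ preserves supports, and it preserves the objects of $\cC$ in the image of each $i_{b'\sharp}$.
\end{lem}
\begin{proof}
Let $i_{b'!}\tau=\Eis_{P_{b'}}i_{b'_*!}\tau$ be in $\cC$, with $\tau$ irreducible. The group $Z(\wh{L_{b'}})^\Gamma$ is generated by $Z(\wh G)^\Gamma$ and its identity component. Both act trivially on $S_\varphi/S_\psi$. So $Z(\wh{L_{b'}})^\Gamma$ acts trivially on the pullback of $\cA$, and the action of this pullback preserves the components of $\Bun_{L_{b'}}$. By Lemma \ref{lem:vb} and (b), $\cA*i_{b'!}\tau$ is supported on $\{b''\ge b'\}$.

Hence $\cA*-$ preserves the sheaves supported on any upward closed set. As $\cA$ is self-dual, it also preserves their left orthogonal, which consists of the sheaves supported on the complement. This proves the first claim. The image of $i_{b'\sharp}$ is the left orthogonal of the sheaves supported below $b'$, inside those supported on $\{b''\le b'\}$. So the second claim follows in the same way.
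\end{proof}

A semi-orthogonal decomposition with $\cA$-stable pieces lifts to modules, by taking preimages under $\su$. Thus $i_{b'!}i_{b'}^*$, $i_{b'\sharp}i_{b'}^*$ and $\Theta_{b'}$ lift to $\wt\cC$, compatibly with $\su$ and $\sv$. We denote the lifts by the same symbols. Let $\wt\cC_{b'}$ be the category of modules supported at $b'$. The lift of $\Theta_{b'}$ is fully faithful on $\wt\cC_{b'}$, as one checks on free modules.

Let $z=(\eta_b,\cdot)$, viewed as an element of $\Lie Z(\wh L)^\Gamma$. It acts on each $T_V$ on $\wt\cC$. For $\lambda'=N\eta_{b'}$, the actions of $\Fr$ and $z$ on $\Theta_{b'}$ define commuting natural endomorphisms $t_{b'}$ and $\zeta_{b'}$ of the objects of $\wt\cC_{b'}$. By Lemma \ref{lem:top}, the first one lifts the central element $t_{b'}$. The second one is semisimple, and its eigenvalues are among the numbers $(\eta_b,\mu)$ with $\mu$ a weight of $V_{\lambda'}$.

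Let $\epsilon\in H^1(W_E,\Lambda)$ be the unramified class with $\epsilon(\Fr)=\pm1$. Viewing $z$ as a map $1\to\hg$ of representations of ${}^LL$, we define
\[
 \partial\colon\su\xrightarrow{\ z\ }\fT\su\xrightarrow{\ \epsilon\ }\fT\su[1]\xrightarrow{\ a\ }\su[1].
\]
It gives an extension $\su\xrightarrow{i}\sfE\xrightarrow{p}\su$ of exact functors $\wt\cC\to\cC$. The functor $\sfE$ respects the semi-orthogonal decompositions above, because $\su$ does. So it commutes with $i_{b'!}i_{b'}^*$ and $i_{b'\sharp}i_{b'}^*$.

\begin{lem}\label{lem:jet}
For one choice of the sign of $\epsilon$, we have
\[
 \sfE(t_{b'})=t_{b'}\circ(1+i\zeta_{b'}p)
\]
on $\wt\cC_{b'}$ for every $b'$. On the right, $t_{b'}$ is the central element acting on the value of $\sfE$.
\end{lem}
\begin{proof}
Put $V=V_{\lambda'}$. Proposition \ref{prop:comm} gives $\partial T_V-T_V\partial=\epsilon\cup z$. Restrict the equivariance to the group generated by $\Fr$. The classes of the equivariant extensions $\sfE T_V$ and $T_V\sfE$ then differ by the class of $T_V\su\oplus T_V\su$ with the action of $\Fr$ twisted by $\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$. Hence there is an isomorphism of extensions of functors $\sfE T_V\cong T_V\sfE$ which takes $\sfE(\Fr)$ to $\Fr\circ(1+izp)$. Pass to the stalk at $b'^+$ and use that $\Theta_{b'}$ is fully faithful.
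\end{proof}

Put $\lambda=N\eta_b$. For $\sF\in\cC$ supported at $b$, let $\sv_1\sF$ be the summand of $\sv\sF$ on which $\zeta_b$ acts by $(\eta_b,\lambda)$. Call a representation of $J_b(E)$ \emph{$\psi$-primary} if it is a union of representations of finite length whose constituents have parameter $\psi$.

\begin{lem}\label{lem:lift}
If $\tau$ is $\psi$-primary and $\sF=i_{b!}\tau$, then $\sF\to\su\sv\sF\to\su\sv_1\sF$ is an isomorphism.
\end{lem}
\begin{proof}
We may assume that $\tau$ is irreducible. The eigenspace of $z$ in $V_\lambda$ for the eigenvalue $(\eta_b,\lambda)$ is the line $\Lambda e_\lambda$. Let $\cL$ be the corresponding line bundle on $\cX_L$. Then $\Theta_b\su\sv_1\sF$ is the part of $\iota_*\cL*\sF$ at $b^+$.

Regularity gives $\Lie S_\varphi=\Lie S_\psi$. So $S_\varphi$ meets the unipotent radical of $\wh P$ trivially, and $S_\varphi\cap\wh P=S_\psi$. The stabilizer of $\Lambda e_\lambda$ in $\wh G$ is $\wh P$. Hence the lines $s\Lambda e_\lambda$ for $s\in S_\varphi/S_\psi$ are distinct. They are eigenlines of $\Lie S_\varphi$, and $z$ acts by $(\eta_b,\lambda)$ only on $\Lambda e_\lambda$. So their characters are distinct, and they are linearly independent.

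It follows that the trace map $\iota_*\cL\to\iota_*\iota^*V_\lambda\to V_\lambda$ is injective at the closed point, hence split injective. Therefore $(\iota_*\cL)_n$ is a summand of $(V_\lambda)_n$, and it equals $\cL$ for the top weight. Lemmas \ref{lem:vb} and \ref{lem:top} now give $\Theta_b\su\sv_1\sF\cong\Theta_b\sF$. Thus $\su\sv_1\sF\cong\sF$.

The map in the statement is adjoint to the projection $\sv\sF\to\sv_1\sF$, so it is non-zero. It is an isomorphism by Schur's lemma.
\end{proof}

\section{Parabolic induction in each degree}\label{sec:main}

\begin{prop}\label{prop:clean}
Let $\rho$ be an irreducible representation of $J_b(E)$ whose parameter $\psi$, as a parameter of $L_b$, is $G$-regular. Then $i_{b\sharp}\rho\to i_{b!}\rho$ is an isomorphism.
\end{prop}
\begin{proof}
Let $b'<b$, and put $\Phi=i_{b'!}i_{b'}^*i_{b\sharp}i_b^*$. We must show that $\Phi i_{b!}\rho=0$.

The minimal injective resolution of $\rho$ is finite. By the Artin--Rees lemma over the Bernstein center, its terms are unions of representations of finite length with the same cuspidal support as $\rho$. So it suffices to show that $\Phi i_{b!}\tau=0$ for an injective $\psi$-primary $\tau$ in one Bernstein block.

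Put $\wt\sF=\sv_1i_{b!}\tau$. By Lemma \ref{lem:lift}, $\sfE\wt\sF$ is an extension of $i_{b!}\tau$ by itself. It splits, since $\tau$ is injective. Put $\wt\sG=\Phi\wt\sF$ and $\sG=\su\wt\sG=\Phi i_{b!}\tau$. Then $\sfE\wt\sG\cong\Phi\sfE\wt\sF\cong\sG\oplus\sG$.

Consider the commuting endomorphisms
\[
 \gamma=\Phi(t_b)\,t_{b'}^{-1},\qquad \delta=(\eta_b,N\eta_b)-\zeta_{b'}
\]
of $\wt\sG$. Lemma \ref{lem:jet}, applied at $b$ and at $b'$, gives
\[
 \sfE(\gamma)=\begin{pmatrix}\gamma&\gamma\delta\\0&\gamma\end{pmatrix}.
\]
The eigenvalues of $\zeta_{b'}$ are rational numbers of size at most $N|\eta_b||\eta_{b'}|$, which is less than $N|\eta_b|^2$. So $\delta$ is invertible.

By Lemma \ref{lem:frob}, $\gamma$ has a minimal polynomial $f$ on $\sG$. Since $\su$ is faithful, $f(\gamma)=0$ on $\wt\sG$ as well. Hence
\[
 0=\sfE(f(\gamma))=\begin{pmatrix}f(\gamma)&f'(\gamma)\gamma\delta\\0&f(\gamma)\end{pmatrix},
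\]
and $f'(\gamma)=0$ on $\sG$. As $\Lambda$ has characteristic zero, $f$ is constant. Thus $\sG=0$.
\end{proof}

From now on, $P$ is any standard parabolic with Levi factor $L$, and $\psi$ is a semisimple parameter of $L$.

\begin{prop}\label{prop:supp}
Assume that $\psi$ is $G$-regular. Let $c\in B(L)$ be arbitrary, with image $b'$. For $\tau\in D(J_c(E))$ finite with parameter $\psi$, there is a natural isomorphism
\[
 \Eis_Pi_{c!}\tau\cong i_{b'!}\Ind_{P_c(E)}^{J_{b'}(E)}\tau .
\]
\end{prop}
\begin{proof}
Let $M\subset L$ be the centralizer of $\eta_c$, and $c_*\in B(M)$ the basic reduction of $c$. Let $Q_0\subset P$ be the preimage of the Harder--Narasimhan parabolic of $c$ in $L$. Then $\Eis_Pi_{c!}=\Eis_{Q_0}i_{c_*!}$.

Let $Q_1$ be the parabolic with Levi factor $M$ whose roots are those positive on $\eta_c$, together with the roots of $Q_0$ vanishing on $\eta_c$. By \eqref{eq:eis}, $\Eis_{Q_1}i_{c_*!}\tau$ is the right hand side of the claim.

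Join $Q_0$ to $Q_1$ by a minimal gallery of parabolics with Levi factor $M$. It crosses only the walls of roots $\alpha$ of $U_P$ with $\langle\alpha,\eta_c\rangle<0$. Let $Q,Q'$ be consecutive members, and let $M'\supset M$ be the Levi subgroup of their common wall. The roots of the split center of $M$ in $M'$ are proportional to $\alpha$, so none of them occurs in $L$. Hence $\hm'/\hm$ is a summand of $\hg/\hl$, and the $M$-parameters of the constituents of $\tau$ are $M'$-regular.

Let $c'\in B(M')$ be the image of $c_*$. By \eqref{eq:eis}, the Eisenstein series of $i_{c_*!}\tau$ for $Q\cap M'$ and $Q'\cap M'$ are $i_{c'\sharp}\tau$ and $i_{c'!}\tau$. They are naturally isomorphic by Proposition \ref{prop:clean} for $M'$. By transitivity, $\Eis_Qi_{c_*!}\tau\cong\Eis_{Q'}i_{c_*!}\tau$.
\end{proof}

\begin{lem}\label{lem:split}
If $\sG$ is finite with $G$-regular parameter $\psi$, then the filtration of $T_V\Eis_P\sG$ splits $W_E$-equivariantly.
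\end{lem}
\begin{proof}
For $n\ne0$, the perfect complex $R\Gamma(W_E,\hg_n)$ on $\cX_L$ vanishes at the closed point, so it is zero. Hence $R\Gamma(W_E,T_{\hg_n}\sG)=0$. The bifiltration of Lemma \ref{lem:fil} then gives a filtered isomorphism
\[
 T_V\Eis_PR\Gamma(W_E,T_{\hl}\sG)\cong T_V\fT\Eis_P\sG .
\]
Precompose it with the map induced by $d\xi\colon1\to\hl$, and postcompose it with $\mathrm{act}$. We obtain a filtered equivariant endomorphism of $T_V\Eis_P\sG$ which acts on $\gr_n$ by $n$. Its generalized eigenspaces split the filtration.
\end{proof}

Let $b_0\in B(L)$ be $P$-dominant with image $b$, so that $i_{b!}=\Eis_Pi_{b_0!}$. We refine the filtration of Lemma \ref{lem:fil} by the Harder--Narasimhan strata of $\Bun_L$. Then $R\Gamma(G,b,b',V)[\rho]$ has a finite filtration with graded pieces
\[
 R\Gamma^c=i_{b'}^*\Eis_P\,i_{c!}\,R\Gamma(L,b_0,c,V|_{{}^LL})[\rho],\qquad c\in B(L).
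\]
By construction, $R\Gamma^c$ is the contribution of the stratum indexed by $c$ in the introduction.

\begin{thm}\label{thm:main}
Let $\rho$ be an irreducible representation of $J_b(E)$ whose parameter $\psi$ is $G$-regular. Let $b'\in B(G)$ and $V\in\Rep({}^LG)$. Then $R\Gamma^c=0$ unless $c\mapsto b'$, and there is a $J_{b'}(E)\times W_E$-equivariant isomorphism
\begin{equation}\label{eq:HV}
 R\Gamma(G,b,b',V)[\rho]\cong\bigoplus_{c\mapsto b'}\Ind_{P_c(E)}^{J_{b'}(E)}R\Gamma(L,b_0,c,V|_{{}^LL})[\rho].
\end{equation}
\end{thm}
\begin{proof}
The vanishing follows from Proposition \ref{prop:supp}. By Lemma \ref{lem:split}, the left hand side of \eqref{eq:HV} is $i_{b'}^*\Eis_P\sG$ with $\sG=T_Vi_{b_0!}\rho$.

Filter $\sG$ by the open subsets $\{|\eta_c|\le R\}$ of $\Bun_L$. Points with the same norm are incomparable by (a), so each graded piece is the direct sum of its stalks. By Proposition \ref{prop:supp}, only the piece of norm $|\eta_{b'}|$ contributes, and it gives the right hand side.
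\end{proof}

\begin{rem}\normalfont
The vanishing also holds with the constant coefficients on $\cM^\mu_{b,b'}$ used in \cite{GI}. Indeed, the contribution of a stratum is exact in the coefficient sheaf, and the extension by zero from a Schubert cell is geometrically an iterated extension of shifted Satake sheaves.

For basic $b'$ and regular $\psi$, the $\rho$-part of the cohomology of $\cM^\mu_{b,b'}$ is thus that of the locus induced from $\mathcal P^\mu_{b,b'}$, in the notation of \cite{GI}. If the triple is Hodge--Newton reducible for some $L_1\supset L$, one can first apply \cite[Theorem 1.3]{Wu}. Then $L_1$-regularity of $\psi$ is enough for \eqref{eq:HV}.
\end{rem}

\section{Necessity of regularity}\label{sec:conv}
We consider the following conditions on $\psi$.
\begin{itemize}
\item[(HV)] For all $P$-dominant $b_0$, all irreducible $\rho$ with parameter $\psi$, and all $V$ and $b'$, we have $R\Gamma^c=0$ unless $c\mapsto b'$.
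\item[$(\dagger)$] There is a Levi subgroup $M\subset L$ and a parameter $\psi_M$ inducing $\psi$ such that $H^2(W_E,\hm\circ\psi_M)=0$, and $\psi_M$ is the parameter of a non-zero finite sheaf on $\Bun_M$.
\end{itemize}
If $M$ is minimal such that $\psi$ factors through ${}^LM$, then $\psi_M$ is cuspidal and the $H^2$ vanishes. So $(\dagger)$ only asks that this cuspidal parameter occur. This is known for tori and for products of general linear groups \cite[IX.6.5, IX.7.4]{FS}. If $H^2(W_E,\hl\circ\psi)=0$ and $\psi$ is the parameter of some $\rho$, we can take $M=L$.

\begin{thm}\label{thm:conv}
If $\psi$ satisfies {\rm(HV)}, then
\begin{equation}\label{eq:acyc}
 R\Gamma(W_E,T_{\hg/\hl}\,\sG)=0
\end{equation}
for every finite sheaf $\sG$ on $\Bun_L$ with parameter $\psi$. Under $(\dagger)$, condition {\rm(HV)} is equivalent to the $G$-regularity of $\psi$.
\end{thm}
\begin{proof}
Assume (HV). In the first two steps, all sheaves on $\Bun_L$ are finite with parameter $\psi$.

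\emph{Step 1: orthogonality.} Any $i_{c!}\tau$ with $\tau$ irreducible is a twist $T_\lambda i_{b_0!}\tau$ with $b_0$ $P$-dominant. So it is a summand of $T_Vi_{b_0!}\tau$, where $V$ has extremal weight $\lambda$. By (HV), $\Eis_Pi_{c!}\tau$ is supported at the image of $c$.

Let $c$ be $P^-$-dominant, with image $\bar c$. The fiber of $i_{c\sharp}\tau\to i_{c!}\tau$ is supported at points $c'<c$. These are again $P^-$-dominant, and their images differ from $\bar c$. Since $\Eis_Pi_{c\sharp}\tau=i_{\bar c\sharp}\tau$, we get
\[
 \Eis_Pi_{c!}\tau\cong i_{\bar c!}\tau=\Eis_{P^-}i_{c!}\tau .
\]
By induction on $c$, this sheaf lies in the triangulated category generated by sheaves $i_{\bar c'\sharp}\tau'$ with $c'\le c$. As $i_{\bar c'\sharp}$ is left adjoint to $i_{\bar c'}^*$, it follows that
\begin{equation}\label{eq:orth}
 R\Hom(\Eis_{P^-}\sG',\Eis_{P^-}\sG'')=0
\end{equation}
whenever $\sG'$ and $\sG''$ have $P^-$-dominant supports and lie on different components of $\Bun_L$.

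\emph{Step 2: proof of \eqref{eq:acyc}.} Take $V=V_\lambda$ with $\lambda$ strictly dominant. We may assume that $\sG$ lies on one component. Twisting commutes with Hecke operators. So we may also assume that $\sG$, $T_{\hg}\sG$, $T_V\sG$ and $T_{\hg}T_V\sG$ have $P^-$-dominant supports. Put $\sF=\Eis_{P^-}\sG$.

By \eqref{eq:orth}, the filtrations of Lemma \ref{lem:fil} on $T_{\hg}\sF$, $T_V\sF$ and $T_{\hg\boxtimes V}\sF$ split uniquely. In particular,
\[
 \fT\sF=\bigoplus_n\sF_n,\qquad \sF_n=\Eis_{P^-}R\Gamma(W_E,T_{\hg_n}\sG).
\]
Let $n\ne0$. By \eqref{eq:orth}, $a$ vanishes on $\sF_n$. So $T_Va$ vanishes on $T_V\sF_n$.

Under $T_V\fT\cong\fT T_V$, the summand $T_V\sF_n$ becomes
\[
 \bigoplus_k\Eis_{P^-}R\Gamma(W_E,T_{\hg_n}T_{V_k}\sG).
\]
By naturality, $aT_V$ maps the $k$-th term to $\Eis_{P^-}T_{V_k}\sG$. This map is zero, also equivariantly, by \eqref{eq:orth}. Proposition \ref{prop:comm} now shows that $\mathrm{act}$ vanishes on $T_V\sF_n$.

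By adjunction, the map $\sF_n\to R\Gamma(W_E,T_{\End V}\sF)$ induced by $\hg\to\End V$ is zero. But this map is split injective. Indeed, $[\hg,\hg]\to\End V$ is split injective, and $\sF_n$ is a summand of $R\Gamma(W_E,T_{[\hg,\hg]}\sF)$. Hence $\sF_n=0$. Since $\Eis_{P^-}$ is conservative on the sheaves in question, we obtain \eqref{eq:acyc}.

\emph{Step 3: regularity.} Assume $(\dagger)$, and let $\sG_M\ne0$ be finite with parameter $\psi_M$. Let $Q\subset L$ be a parabolic with Levi factor $M$. After twisting, $\sG_M$ lies on one component, and $T_{\hg}\sG_M$ has $Q$-dominant support.

Apply \eqref{eq:acyc} to $\Eis_Q\sG_M$. The graded pieces given by Lemma \ref{lem:fil} have disjoint supports, so they all vanish. Hence
\[
 R\Gamma(W_E,T_{\hg/\hl}\,\sG_M)=0 .
\]

Since $H^2(W_E,\hm\circ\psi_M)=0$, the monodromy operator of the universal parameter vanishes on $\cX_M$. Let $\cV$ be the bundle of inertia invariants of $\hg/\hl$. Then $R\Gamma(W_E,\hg/\hl)$ is a direct sum of shifts of the fibers of $\Fr-1$ on $\cV$ and on $\cV(-1)$.

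Suppose that $\psi$ is not regular. By Hensel's lemma, one of these two bundles has a $\Fr$-stable summand $\cV'\ne0$ on which $\Fr-1$ is nilpotent modulo $\mathfrak m_{\psi_M}$. Then $\Fr-1$ is nilpotent on $\cV'*\sG_M$. This sheaf is non-zero, because $\cO$ is a summand of $\cV'^\vee\otimes\cV'$. So the fiber of $\Fr-1$ on it is non-zero, a contradiction.

The reverse implication is Theorem \ref{thm:main}.
\end{proof}

\section{Arbitrary representations}\label{sec:all}
Let $b_0\in B(L)$ be $P$-dominant with image $b$, and let $\rho$ be any irreducible representation of $J_b(E)$. We write $H^i_G$ and $H^i_L$ for the cohomology groups of the left and right hand sides of \eqref{eq:HV}.

\begin{thm}\label{thm:all}
There are representations $\Pi^i$ of $J_{b'}(E)\times W_E$ of finite length, almost all zero, such that
\[
 [H^i_G]=[H^i_L]+[\Pi^i]+[\Pi^{i+1}]
\]
in the Grothendieck group for every $i$.
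\end{thm}
\begin{proof}
Put $R=\Lambda[t^{\pm1}]$. View $\xi$ as a rational character of $L$, and let $\chi=t^{\mathrm{val}\circ\xi}$. Let $F$ and $F'$ be the two sides of \eqref{eq:HV} for $\rho\otimes\chi$, with coefficients in $R$. Their invariants under an open pro-$p$ subgroup $K$ are perfect over $R$ \cite[Theorem IX.2.2]{FS}, and their formation commutes with specialization. Each summand of $F'$ is obtained from the untwisted one by twisting with characters before inducing \cite[\S4.2]{HI}. So $H^i(F')^K$ is free over $R$.

The cocharacter $\xi$ has only non-zero weights on $\hg/\hl$. Hence the parameter of $\rho\otimes\chi_s$ is $G$-regular for all but finitely many $s\in\Lambda^\times$. Let $f$ be in the Hecke algebra of level $K$, and let $w\in W_E$. The traces of $f\times w$ on $H^i(F)^K/\text{torsion}$ and on $H^i(F')^K$ are elements of $R$. By Theorem \ref{thm:main} they agree at almost all $s$, so they are equal.

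Let $\Pi^i$ be the kernel of $t-1$ on $H^i(F)$. We have exact sequences
\[
 0\to H^i(F)/(t-1)\to H^i_G\to\Pi^{i+1}\to0 .
\]
The groups $H^i_G$ have finite length and almost all vanish, so the same holds for the $\Pi^i$. On the finite-dimensional torsion submodule of $H^i(F)^K$, the kernel and cokernel of $t-1$ have the same trace. Therefore $[H^i(F)/(t-1)]=[H^i_L]+[\Pi^i]$, and the claim follows.
\end{proof}

Finally we show that Hodge--Newton reducibility cannot be dropped from \cite[Theorem 4.26]{GI} without a condition on $\rho$. Let $b'$ be basic, and assume that $\cM^\mu_{b,b'}$ is non-empty. With our signs, reducibility for $L$ amounts to the existence of $c\mapsto b'$ such that $\eta_c-\eta_{b_0}-w_0\bar\mu$ lies in the span of the coroots of $L$. Here $\bar\mu$ is the Galois average of $\mu$, and $w_0$ is the longest Weyl element.

\begin{prop}\label{prop:HN}
Assume that $(b,b',\mu)$ is not Hodge--Newton reducible for $L$. Put $V=r_\mu$ and $d=\langle2\rho_G,\mu-\eta_b\rangle$. Then $H^d_L=0$ for every $\rho$, while $H^d_G\ne0$ for some character $\rho$.
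\end{prop}
\begin{proof}
Up to a modulus twist of $\rho$ and an induction of the Weil action, $R\Gamma(G,b,b',r_\mu)[\rho]$ is
\[
 R\Gamma_{\mathrm c}(\cM^{\le\mu}_{b,b',\mathbb C_p},\mathrm{IC})\otimes^{\mathbb L}_{J_b(E)}\rho\,[\langle2\rho_G,\eta_b\rangle]
\]
(\cite[IX.3]{FS}, \cite[\S4]{HI}). It lies in degrees at most $d$. Its cohomology in degree $d$ is obtained from the top cohomology of $\cM^\mu_{b,b'}$ by taking $\rho$-coinvariants. The trace map makes the trivial representation a quotient of this top cohomology. So $H^d_G\ne0$ for a suitable character.

Now consider a constituent of $V|_{\wh L}$, with lowest weight $\mu'$, which contributes to $R\Gamma(L,b_0,c,V)[\rho]$ for some $c\mapsto b'$. Then $\eta_c-\eta_{b_0}-\bar\mu'$ is in the span of the coroots of $L$, and $\eta_c$ is central in $G$. By the same bound for $L$, the contribution lies in degrees at most
\[
 -\langle2\rho_L,\mu'+\eta_{b_0}\rangle=-\langle2\rho_G,\mu'+\eta_{b_0}\rangle .
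\]
This is less than $d$ unless $\mu'$ is a Galois conjugate of $w_0\mu$. That case is excluded by the hypothesis.
\end{proof}

\end{document}
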